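\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\G{\mathbb{G}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cW{\mathcal{W}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\d{\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title{\Large\bf A universal $N\log N$ law for the level sets of a branching random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Z_n(x)$ be the number of particles below $x$ in generation $n$ of a supercritical branching random walk, and let $N=\E Z_n(x)/n$. We prove that, with high probability, $Z_n(x)=0$ when $N\to0$, and $Z_n(x)$ is equivalent to a martingale limit times $N\log N$ when $N\to\infty$. Nothing is assumed on the tails of the displacements. One formula therefore covers the boundary case, the first order phase transition outside the boundary case, and displacements with no exponential moment, at all levels from the bulk to the edge. We deduce a lever rule at the first order transition, the location of the intermediate order statistics, and the convergence of the renormalized additive martingale limits at the critical parameter without a variance condition. The main tool is a distribution-free ballot theorem, proved by entropy inequalities.
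\end{abstract}

\section{Introduction and main results}

\subsection{Background introduction}

Let $\mathscr L$ be a point process on $\R$ with $\nu$ points, where $\mu:=\E\nu\in(1,\infty)$. The branching random walk with reproduction law $\mathscr L$ starts from one particle at $0$. Every particle has children whose displacements from their parent form an independent copy of $\mathscr L$. We write $|u|$ and $V(u)$ for the generation and position of a particle $u$, and $u_i$ for its ancestor in generation $i$. Let $\cF_n$ be generated by the first $n$ generations, and let $\P^*$ be $\P$ conditioned on survival. This paper concerns
\[
Z_n(x):=\#\{|u|=n:\ V(u)\le x\},\qquad x\in\R .
\]
The minimum $M_n$ of generation $n$ is the first point at which this function is positive.

The mean of $Z_n(x)$ is a random walk probability. Under $\bP$, let $Y,Y_1,Y_2,\dots$ be i.i.d.\ with law $\mu^{-1}\E[\mathscr L(\cdot)]$, and put $S_n:=Y_1+\dots+Y_n$ and $F_n(x):=\bP(S_n\le x)$. Then $\E Z_n(x)=\mu^nF_n(x)$. The problem is to pass from this mean to the typical value of $Z_n(x)$, which can be much smaller.

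The known answers depend on the log-generating function $\phi(\theta):=\log(\mu\bE e^{-\theta Y})$, $\theta\ge0$. When $\phi(\theta)<\infty$, let the steps be i.i.d.\ with law $\mu e^{-\theta y-\phi(\theta)}\bP(Y\in\d y)$ under $\bP_\theta$, and set
\[
V_\theta(u):=\theta V(u)+|u|\phi(\theta),\qquad W_n(\theta):=\sum_{|u|=n}e^{-V_\theta(u)},\qquad s(\theta):=\bE_\theta[\theta Y+\phi(\theta)].
\]
The additive martingale $W_n(\theta)$ has an a.s.\ limit $W_\infty(\theta)$. The \emph{entropy} $s$ satisfies $s(0)=\log\mu$ and $s(\theta)=\phi(\theta)-\theta\phi'(\theta-)$ for $\theta>0$. With $y_*:=\operatorname{ess\,inf}Y\in[-\infty,\infty)$, we always suppose that
\begin{equation}\label{A1}
\mu\,\bP(Y=y_*)<1 .
\end{equation}
This holds, for instance, if $Y$ is unbounded below or has no atoms. It excludes only the percolation-type regime called case (III) in \cite{CH}. Under \eqref{A1}, the function $s$ is continuous and strictly decreasing on $\{\phi<\infty\}$, with values in $[-\infty,\log\mu]$, and
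\[
\theta_c:=\sup\{\theta\ge0:\ \phi(\theta)<\infty,\ s(\theta)\ge0\}
\]
is finite. As $\phi(\theta)/\theta$ decreases on $(0,\theta_c)$, we have $\phi(\theta_c)<\infty$ and $s(\theta_c)\ge0$. If $s(\theta_c)>0$, then $\phi=\infty$ on $(\theta_c,\infty)$.

Biggins found the exponential growth rate of $Z_n(an)$ in \cite{B77}. In \cite{B79,B92} he obtained sharp estimates in the bulk: near $-n\phi'(\theta)$, for $0<\theta<\theta_c$, the number of particles is equivalent to $W_\infty(\theta)$ times its mean. Beyond this range, three regimes have been studied by different methods.

\paragraph{Boundary case: $s(\theta_c)=0$.} Suppose that $Y$ has finite variance under $\bP_{\theta_c}$. After the works \cite{AR,HS}, A\"id\'ekon \cite{Aid} proved the convergence in law of the centred minimum, and Madaule \cite{Mad17} that of the extremal process. Level sets between the edge and the bulk are understood for branching Brownian motion. There Cortines, Hartung and Louidor \cite{CHL} showed that the extremal process grows like $ye^y$ times the limit $D_\infty$ of the derivative martingale (see also \cite{MRR,HLW}), and Flath \cite{Flath} treated sublinear distances from the tip.

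\paragraph{Outside the boundary case: $\theta_c>0$ and $s(\theta_c)>0$.} The phase transition is now of first order. Barral, Hu and Madaule \cite{BHM} obtained the limit law of the minimum when the left tail of $Y$ under $\bP_{\theta_c}$ has a regularly varying density. Chen and Hou \cite{CH}, whose paper is our starting point, obtained the minimum and the extremal process for a stretched exponential density with exponent $b<\frac12$. Both proofs follow a single large jump, and they need the precise form of the tail.

\paragraph{Heavy tails: $\theta_c=0$.} The extremes were studied by Durrett \cite{Dur} for regularly varying displacements, and in \cite{Gan,DGH,DG} for stretched exponential ones. Stonner \cite{Sto} recently proved a one-big-jump theorem for weighted particle counts in a different setting, where the mean number of children is infinite and the associated walk has a regularly varying right tail.

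\medskip
We show that the level sets obey the same law in the three regimes, and that this law needs no regularity of the displacement distribution.

\subsection{Main results}

Apart from \eqref{A1}, our only assumption is on the number of children: for some $C_0<\infty$,
\begin{equation}\label{A2}
\E[\nu\,\mathscr L(E)]\le C_0\,\E[\mathscr L(E)]\qquad\text{for all Borel sets }E\subset\R .
\end{equation}
It holds if $\nu$ is bounded, whatever the dependence between siblings. It also holds if $\E\nu^2<\infty$ and the displacements are i.i.d.\ and independent of $\nu$. The law of $Y$ may be lattice and need not have any finite moment. Define
\[
N_n(x):=\frac{\E Z_n(x)}{n},\qquad \vartheta(a):=\operatorname*{arg\,min}_{0\le\theta\le\theta_c}\,\{\phi(\theta)+a\theta\}.
\]
The function $\vartheta$ is continuous and non-increasing, with limits $\theta_c$ at $-\infty$ and $0$ at $+\infty$.

\begin{thrm}\label{thm1}
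Assume \eqref{A1} and \eqref{A2}. There are finite random variables $\cW(\theta)$, $0\le\theta\le\theta_c$, each a.s.\ positive on survival, such that
\[
\cW(\theta)=\frac{W_\infty(\theta)}{s(\theta)}\qquad\text{whenever }s(\theta)>0,
\]
and the following hold.
\begin{itemize}
\item[(i)] For every $\varepsilon>0$,
\[
\lim_{A\to\infty}\ \sup_{(n,x):\,N_n(x)\ge A}\P\left(\left|\frac{Z_n(x)}{N_n(x)\log N_n(x)}-\cW\big(\vartheta(x/n)\big)\right|>\varepsilon\right)=0 .
\]
\item[(ii)] There is $C<\infty$ such that $\P(Z_n(x)\ge1)\le CN_n(x)^{7/8}$ for all $n$ and $x$.
\end{itemize}
\end{thrm}

For $\rho\in[0,\log\mu]$, let $\theta_\rho\in[0,\theta_c]$ be the solution of $s(\theta_\rho)=\max\{\rho,s(\theta_c)\}$. For exponentially large level sets, the theorem takes the following form.

\begin{cor}[Lever rule]\label{cor}
Assume \eqref{A1} and \eqref{A2}. If $\frac1n\log\E Z_n(x_n)\to\rho>0$, then in probability
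\[
\frac{Z_n(x_n)}{\E Z_n(x_n)}\longrightarrow\frac{\rho}{\max\{\rho,s(\theta_c)\}}\,W_\infty(\theta_\rho).
\]
In particular, suppose as in \cite{BHM,CH} that $\phi(1)=0$, $m:=-\phi'(1-)>0$ and $\phi(1+)=\infty$. Then $Z_n(an)/\E Z_n(an)\to\frac amW_\infty(1)$ for every $a\in(0,m]$.
\end{cor}

The next result identifies the one value of $\cW$ which Theorem \ref{thm1} does not specify.

\begin{thrm}\label{thm2}
Assume \eqref{A1} and \eqref{A2}. The map $\theta\mapsto\cW(\theta)$ is continuous in probability on $[0,\theta_c]$. In particular, in the boundary case $W_\infty(\theta)/s(\theta)$ converges in probability as $\theta\uparrow\theta_c$, and the limit $\cW(\theta_c)$ is finite and a.s.\ positive on survival.
\end{thrm}

Suppose that $\phi(1)=\phi'(1-)=0$ and $\sigma^2:=\phi''(1-)<\infty$, so that $s(\theta)\sim\sigma^2(1-\theta)$. Under further moment conditions, Madaule \cite{Mad16} proved that $W_\infty(\theta)/(1-\theta)\to2D_\infty$; see \cite{CP} for refinements for branching Brownian motion. In that situation $\cW(1)=2D_\infty/\sigma^2$. Theorem \ref{thm2} shows that the entropy remains the right normalization when $\sigma^2=\infty$, with no stable domain of attraction.

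Finally, let $M_n^{(\kappa)}$ be the $\kappa$-th smallest position in generation $n$, equal to $\infty$ if there are fewer than $\kappa$ particles. For $0<t<\mu^n/n$, put
\[
\alpha_n(t):=\min\{x:\ N_n(x)\ge t\},\qquad \alpha_n:=\alpha_n(1).
\]

\begin{thrm}\label{thm3}
Assume \eqref{A1} and \eqref{A2}.
\begin{itemize}
\item[(i)] Suppose that $Y$ has no atoms. Let $\kappa_n\to\infty$ be integers with $\kappa_n=o(\mu^n)$ and $\frac1n\log\kappa_n\to\rho$. Then in $\P^*$-probability,
\[
\frac{\log\kappa_n}{\kappa_n}N_n\big(M_n^{(\kappa_n)}\big)\longrightarrow\frac1{\cW(\theta_\rho)},
\]
and, if $\theta_\rho>0$,
\[
M_n^{(\kappa_n)}-\alpha_n\Big(\frac{\kappa_n}{\log\kappa_n}\Big)\longrightarrow-\frac{\log\cW(\theta_\rho)}{\theta_\rho}.
\]
\item[(ii)] If $\theta_c>0$, then $M_n-\alpha_n$ is tight under $\P^*$.
\end{itemize}
\end{thrm}

Part (ii) applies in particular to the tails of \cite{CH} for every $b\in(0,1)$.

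\begin{remark}
Assumption \eqref{A1} cannot be dropped. For binary branching with independent fair $\{0,1\}$-valued displacements, $N_n(2)\to\infty$, whereas $M_n\to\infty$ by \cite{Bra}. Assumption \eqref{A2} is stronger than the $L\log L$ condition of \cite{BHM,CH}, and we have not tried to optimize it. We make no claim about almost sure convergence, nor about limit laws when $N_n(x)$ is of order one.
\end{remark}

\subsection{Proof strategies and discussions}

In this generality no asymptotic formula for $F_n(x)$ is available, and a typical path may make no large jump, one, or many. We therefore measure positions in a coordinate built from the distribution functions themselves:
\[
\ell_k(z):=\log\E Z_k(z)=\log(\mu^kF_k(z)).
\]
Condition the walk on $S_n\le x$ and reveal its steps from the last one backwards. When $k$ steps remain, their sum must be at most $z_k:=x-(S_n-S_k)$. The main observation is that $\ell_k(z_k)/k$ is a supermartingale for every step law, and that it loses only $O(\log(j+1)/n)$ in mean during the first $j\le n/2$ steps. It can thus replace the backward martingale $S_k/k$ in the usual proof of the ballot theorem (see \cite{Tak} for ballot theorems). We stop when $N_k(z_k)$ falls below $1$. The initial value of $k^{-1}\log N_k(z_k)$ is $n^{-1}\log N$, and this factor turns the mean $nN$ into $N\log N$.

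The truncation by a barrier follows the pattern of \cite{Aid,BHM,CH}. The role of a ballot factor $1/n$ in locating the minimum is known from \cite{McD,AR}. Here the barrier at time $k$ constrains only the displacements after time $k$, which makes the second moment estimate very short. Particles that cross it are removed by a fractional moment induction. A Choquet--Deny type argument then shows that every subsequential limit is an endogenous fixed point of the smoothing transform. By \cite{ABM} it is determined up to a constant, and our ballot theorem determines the constant. The entropy approach to conditioned walks goes back to Csisz\'ar \cite{Csi}.

Section \ref{S2} contains the random walk estimates. In Section \ref{S3} we prove Theorems \ref{thm1} and \ref{thm2}, given Proposition \ref{key}. Theorem \ref{thm3} is proved in Section \ref{S4}, and Proposition \ref{key} in Section \ref{S5}.

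Notation convention: $a\lesssim b$ means $a\le Cb$ with $C$ depending only on the law of $\mathscr L$. We write $t^\pm$ for the positive and negative parts of $t$. Convergence in probability is metrized by $d(\xi,\xi'):=\E[|\xi-\xi'|\wedge1]$. Sequences $(x_n)$ may be indexed by any infinite subset of $\N$.

\section{Properties of the conditioned random walk}\label{S2}

Put $\Gamma(a):=\inf_{\beta\ge0}\{\phi(\beta)+a\beta\}$. The Cram\'er--Chernoff theorem holds for every step law (see \cite[Section 2.2.1]{DZ}). It states that
\begin{equation}\label{cramer}
\ell_n(x)\le n\Gamma(x/n)\qquad\text{and}\qquad\lim_{n\to\infty}\ell_n(an)/n=\Gamma(a),\qquad a,x\in\R .
\end{equation}
The function $\Gamma$ is non-decreasing. It is finite and concave, hence continuous, on $(y_*,\infty)$. If $y_*$ is finite, then $\Gamma(y_*)=\log(\mu\bP(Y=y_*))<0$.

When $F_n(x)>0$, we write $\bP_{n,x}:=\bP(\,\cdot\mid S_n\le x)$. We call $(x_n)$ a \emph{$\theta$-sequence} if
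\[
\liminf_n\ell_n(x_n)/n\ge0\qquad\text{and}\qquad\vartheta(x_n/n)\to\theta .
\]
We call it \emph{admissible} if in addition $N_n(x_n)\to\infty$.

Let $\Sigma$ be the set of $y$ such that $(y-\varepsilon,y]$ and $[y,y+\varepsilon)$ both have positive mass under the law of $Y$, for every $\varepsilon>0$. It differs from the support of $Y$ by at most countably many non-atoms, so $\bP(Y\in\Sigma)=1$. Let $\G_0$ be the subgroup of $\mathbb Z\times\R$ generated by $\{1\}\times\Sigma$, and let $\G$ be its closure. A subgroup of $\R$ is discrete or dense, so
\begin{equation}\label{sandwich}
\text{for }(j,y)\in\G\text{ and }\varepsilon>0\text{ there are }(j,y'),(j,y'')\in\G_0\text{ with }y-\varepsilon<y'\le y\le y''<y+\varepsilon .
\end{equation}

\begin{lemma}\label{ratio}
(i) If $\ell_n(x_n)/n\to\rho\ge0$, then $\vartheta(x_n/n)\to\theta_\rho$.

(ii) For every $\theta$-sequence $(x_n)$ and every $(j,y)\in\G$,
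\begin{equation}\label{eq:ratio}
\ell_{n-j}(x_n-y)-\ell_n(x_n)\longrightarrow-\theta y-j\phi(\theta).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\theta_c>0$ and let $(x_n)$ be a $\theta$-sequence. We show that
\begin{equation}\label{sharp}
\ell_n(x_n)=n\phi(\theta)+\theta x_n+o(n).
\end{equation}
By \eqref{cramer}, $x_n/n$ is bounded below, so we may assume that $x_n/n\to a\in(-\infty,\infty]$. If $a=\infty$, then $\theta=0$ and $F_n(x_n)\ge F_1(x_n/n)^n=e^{-o(n)}$. If $a<\infty$, then $\Gamma(a)\ge0$ by \eqref{cramer}. Hence $a>y_*$ and $\ell_n(x_n)/n\to\Gamma(a)$. The infimum defining $\Gamma(a)$ is attained in $[0,\theta_c]$. Indeed, either $\phi=\infty$ beyond $\theta_c$, or $s(\theta_c)=0$ and $\phi'(\theta_c)+a=(\phi(\theta_c)+a\theta_c)/\theta_c\ge0$. So $\Gamma(a)=\phi(\theta)+a\theta$, which gives \eqref{sharp}.

Part (i) is trivial if $\theta_c=0$. Otherwise, pass to a subsequence as above. If $\theta=0$, then $\rho=s(0)$. If $0<\theta<\theta_c$, then $a=-\phi'(\theta)$ and $\rho=s(\theta)$. If $\theta=\theta_c$, then $a\le-\phi'(\theta_c-)$ and $\rho\le s(\theta_c)$. In each case $\theta=\theta_\rho$.

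\textbf{Step 2.} We show that, for every $\theta$-sequence and every Borel set $E$,
\begin{equation}\label{gibbs}
\bP_{n,x_n}(Y_1\in E)\longrightarrow\bP_\theta(Y\in E).
\end{equation}
For $\varepsilon\in(0,\frac12)$, let $\mathcal D$ be the event that $|\sum_{i\le n}(1_E(Y_i)-\bP_\theta(Y\in E))|>2\varepsilon n$. By exchangeability, it suffices to prove that $\bP_{n,x_n}(\mathcal D)\to0$. If $\theta_c>0$, a change of measure and \eqref{sharp} give $\bP_{n,x_n}(\mathcal D)\le e^{o(n)}\bP_\theta(\mathcal D)$, and Hoeffding's inequality concludes.

Suppose that $\theta_c=0$, so that $\theta=0$ and $\Gamma\equiv\log\mu$. Choose $\delta\in(0,\varepsilon)$ such that $\{1,\dots,n\}$ has at most $e^{\varepsilon^2n}$ subsets of size at most $\delta n$. Then choose $D>0$ such that $2\bP(Y<-D)^\delta\le\mu^{-2}$. Under $\bP$, the set $\mathcal I:=\{i\le n:Y_i<-D\}$ has more than $\delta n$ elements with probability at most $\mu^{-2n}$.

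Fix $I$ with $|I|\le\delta n$. On $\mathcal D\cap\{\mathcal I=I,\ S_n\le x_n\}$, we have $\sum_{i\in I}Y_i\le x_n+Dn$, and the part of the sum defining $\mathcal D$ over $i\notin I$ exceeds $\varepsilon n$ in absolute value. By independence and Hoeffding's inequality, this event has probability at most
\[
2e^{-2\varepsilon^2n}\,\bP(S_{|I|}\le x_n+Dn)\le\frac{2e^{-2\varepsilon^2n}F_n(x_n)}{\bP(S_{n-|I|}\le-Dn)}.
\]
The denominator is $e^{-o(n)}$ uniformly in $I$, by \eqref{cramer} with $a=-2D$. Since $F_n(x_n)\ge\mu^{-n}e^{-o(n)}$, we obtain $\bP_{n,x_n}(\mathcal D)\le(\mu^{-n}+2e^{-\varepsilon^2n})e^{o(n)}\to0$.

\textbf{Step 3.} Under $\bP_{n,x_n}$, the law of $Y_1$ has the non-increasing density $F_{n-1}(x_n-y)/F_n(x_n)$ with respect to that of $Y$. At $y\in\Sigma$, this density lies between its averages over $[y,y+\varepsilon)$ and $(y-\varepsilon,y]$. Apply \eqref{gibbs} to these intervals and let $\varepsilon\downarrow0$. This proves \eqref{eq:ratio} for $(1,y)$.

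Since $F_{n+1}(x_n+y)\ge F_n(x_n)F_1(y)$, the levels $x_n+y$ at times $n+1$ also form a $\theta$-sequence. This gives \eqref{eq:ratio} for $(-1,-y)$. The set of pairs for which \eqref{eq:ratio} holds along all $\theta$-sequences is closed under addition, so it contains $\G_0$. By monotonicity in $y$ and \eqref{sandwich}, it contains $\G$.
\end{proof}

For given $n$ and $x$, and for $1\le k\le n$, define
\[
z_k:=x-(S_n-S_k),\qquad\Lambda_k:=\ell_k(z_k),\qquad\cG_k:=\sigma(Y_{k+1},\dots,Y_n).
\]
On $\cG_k$, the measure $\bP_{n,x}$ has density $F_k(z_k)/F_n(x)$ with respect to $\bP$. Under $\bP_{n,x}$, the conditional law of $(Y_1,\dots,Y_k)$ given $\cG_k$ is its law under $\bP_{k,z_k}$. We call this the Markov property. All supermartingales in this section run in the direction of decreasing $k$.

\begin{lemma}\label{entropy}
Let $F_n(x)>0$ and $2\le k\le n$.
\begin{itemize}
\item[(i)] $\bE_{n,x}[e^{\Lambda_k-\Lambda_{k-1}}\mid\cG_k]\le\mu$.
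\item[(ii)] $\bE_{n,x}[\Lambda_{k-1}\mid\cG_k]\le\frac{k-1}k\Lambda_k$.
\item[(iii)] If $\ell_n(x)\ge0$ and $1\le j<n$, then
\[
\bE_{n,x}\Lambda_{n-j}\ge\frac{n-j}n\,\ell_n(x)-\log\mu-2\log(j+1).
\]
\item[(iv)] There are $c_1\in(0,1)$ and $k_1$, depending only on the law of $\mathscr L$, such that for $k\ge k_1$,
\[
\bP_{n,x}(\Lambda_k-\Lambda_{k-1}\ge2c_1\mid\cG_k)\ge c_1\qquad\text{on }\{\Lambda_k\ge-\sqrt k\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Given $\cG_k$, the step $Y_k$ has density $\gamma(y):=F_{k-1}(z_k-y)/F_k(z_k)$ with respect to the law of $Y$, and $\Lambda_k-\Lambda_{k-1}=\log\mu-\log\gamma(Y_k)$. This gives (i). As $\Lambda_k\le k\log\mu$, it also shows that every $\Lambda_k$ is integrable.

(ii) The relative entropy of $\bP_{k,z}$ with respect to $\bP$ is $-\log F_k(z)$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. The $k$ marginals are equal, so $\bE_{n,x}[\log\gamma(Y_k)\mid\cG_k]\le-\frac1k\log F_k(z_k)$. This is (ii).

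(iii) Let $H$ be the relative entropy of the law of $(Y_1,\dots,Y_j)$ under $\bP_{n,x}$ with respect to its law under $\bP$. The density is $F_{n-j}(x-S_j)/F_n(x)$. By exchangeability and (ii),
\begin{equation}\label{H}
H=\bE_{n,x}\Lambda_{n-j}-\ell_n(x)+j\log\mu\le j\log\mu .
\end{equation}
Under $\bP$, the variable $X:=-\log F_j(S_j)$ is stochastically smaller than a standard exponential variable. Hence $\bE e^{jX/(j+1)}\le j+1$. The variational inequality for relative entropy gives
\[
\bE_{n,x}X\le\frac{j+1}j\big(H+\log(j+1)\big)\le H+\log\mu+2\log(j+1).
\]
On the other hand, $S_j\le z_j$ under $\bP_{n,x}$, so (ii) yields $j\log\mu-\bE_{n,x}X\le\bE_{n,x}\Lambda_j\le\frac jn\ell_n(x)$. These two inequalities bound $H$ from below. Inserting that bound in the equality in \eqref{H} gives (iii).

(iv) If the claim failed, the Markov property and compactness would give a $\theta$-sequence $(x_n)$ along which $(\Lambda_n-\Lambda_{n-1})^+\to0$ in $\bP_{n,x_n}$-probability. By Lemma \ref{ratio}(ii) and Scheff\'e's lemma, $\Lambda_n-\Lambda_{n-1}$ converges in law to $\theta Y+\phi(\theta)$ under $\bP_\theta$. This variable is positive with positive probability, because $\bE_\theta e^{\theta Y+\phi(\theta)}=\mu>1$. This is a contradiction.
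\end{proof}

We now introduce the barrier. For an integer $K\ge0$ and $i\le n$, put
\[
R_i:=\log N_i(z_i)+K=\Lambda_i-\log i+K,\qquad A_i:=\{R_j\ge0\text{ for all }i\le j\le n\}\in\cG_i,
\]
\[
p_i:=\bP_{n,x}(A_i),\qquad w_i:=\frac ni\,\bE_{n,x}[e^{-R_i};A_i],\qquad\langle i\rangle:=\min\{i,\,n-i+1\}.
\]
Errors will be measured by
\[
\eta(r,k):=(1+r)^{-1/8}+k^{-1/20}.
\]

\begin{lemma}[Ballot theorem]\label{ballot}
There is an integer $k_*$ such that the following hold whenever $r:=\log N_n(x)+K\ge0$ and $k_*(1+K)^4\le k\le n$.
\begin{itemize}
\item[(i)] $p_k\lesssim(1+r)\,\frac kn\,\langle k\rangle^{-2/5}$.
\item[(ii)] $\sum_{i=k}^nw_i^{3/4}\lesssim(1+r)^{3/4}\eta(r,k)$ and $\sum_{i=k}^nw_i\lesssim(1+r)\eta(r,k)$.
\item[(iii)] If $K=0$ and $k\le n/2$, then
\[
\Big|\frac nk\,\bE_{n,x}\big[\ell_k(S_k)^+;A_k\big]-r\Big|\lesssim(1+r)\eta(r,k).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We take $k_*\ge\max\{4,k_1\}$ such that $\mu^i>i$ and $\log\frac i{i-1}\le c_1$ for all $i\ge k_*$. It will be enlarged twice below. Write $\bE^i:=\bE_{n,x}[\,\cdot\mid\cG_i]$. For $k\le i\le n$, Lemma \ref{entropy}(i), (ii) and the inequality $i\log\frac i{i-1}\le\log i$ give
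\begin{equation}\label{onestep}
\bE^ie^{-R_{i-1}}\le\mu e^{-R_i},\qquad\bE^iR_{i-1}\le R_i+\frac{K-R_i}i .
\end{equation}
Moreover, on $\{R_i\ge0\}$ we have $\Lambda_i\ge-K\ge-\sqrt i$. There, by Lemma \ref{entropy}(iv), $R_{i-1}\le R_i-c_1$ with conditional probability at least $c_1$.

\textbf{Step 1: two Lyapunov functions.} For a constant $B\ge2$, let $h(t):=(B+\sqrt{2+t})1_{\{t\ge0\}}$. Let $\tilde h$ be the concave $C^1$ function which equals $B+\sqrt{2+t}$ for $t\ge-1$ and is affine for $t\le-1$. Then $h\le\tilde h+\tilde h^-$ and $\tilde h^-(t)\le e^{-t-2B}$. For $R\ge0$ and $t\le R-c_1$, the value $\tilde h(t)$ lies at least $\frac{c_1^2}8(2+R)^{-3/2}$ below the tangent to $\tilde h$ at $R$. Hence, if $R:=R_i\ge0$,
\[
\bE^ih(R_{i-1})\le h(R)+\frac{(K-R)^+}i-\frac{c_1^3}8(2+R)^{-3/2}+\mu e^{-R-2B}.
\]
Recall that $i\ge k_*(1+K)^4$. Taking $B$ and $k_*$ large, we get, with $c_2:=c_1^3/16$,
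\begin{equation}\label{lyap1}
\bE^ih(R_{i-1})\le h(R)-c_2(2+R)^{-3/2}.
\end{equation}

Next let $f(t):=t^++\lambda h(t)$, where $\lambda\ge1$ is such that $(\lambda c_2-1)(2+t)^{-3/2}\ge\mu e^{-t}$ for $t\ge0$. Then $2+t\le f(t)\lesssim1+t$ for $t\ge0$, and $f(t)=0$ for $t<0$. Using $t^+\le t+e^{-t}$, \eqref{onestep} and \eqref{lyap1}, we find for $R=R_i\ge0$ that
\[
\bE^if(R_{i-1})\le\Big(1-\frac1i\Big)f(R)+\frac{K+\lambda h(R)}i-(2+R)^{-3/2}.
\]
Here $K\le i^{1/4}$. If $2+R\le i^{1/3}$, the middle term is $O(i^{-3/4})$ and $(2+R)^{-3/2}\ge i^{-1/2}$. So the last two terms have a negative sum once $k_*$ is large. If $2+R>i^{1/3}$, then $K+\lambda h(R)\lesssim i^{-1/12}f(R)$. In both cases
\[
\bE^i\frac{f(R_{i-1})}{i-1}\le\big(1+Ci^{-13/12}\big)\frac{f(R_i)}i .
\]
Thus $f(R_i)1_{A_i}/i$ is a non-negative supermartingale, up to deterministic factors bounded away from $0$ and $\infty$. It follows that, for $k\le i\le n$ and $a>0$,
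\begin{equation}\label{lyap2}
\bE_{n,x}[1+R_i;A_i]\lesssim(1+r)\frac in,\qquad\bP_{n,x}\Big(A_k,\ \max_{k\le j\le n}R_j>a\Big)\lesssim\frac{1+r}a .
\end{equation}

\textbf{Step 2: proof of (i).} Summing \eqref{lyap1} gives
\begin{equation}\label{green1}
\sum_{i=k}^n\bE_{n,x}\big[(2+R_i)^{-3/2};A_i\big]\le h(r)/c_2 .
\end{equation}
With $j:=n-k+1$, this and \eqref{lyap2} imply $p_k\lesssim(1+r)(a^{-1}+(2+a)^{3/2}/j)$. The choice $a=j^{2/5}$ gives $p_k\lesssim(1+r)j^{-2/5}$, which is (i) for $k>n/2$. For $k\le n/2$, we apply this bound from time $2k$, by the Markov property, and then use \eqref{lyap2}:
\[
p_k\lesssim k^{-2/5}\,\bE_{n,x}[1+R_{2k};A_{2k}]\lesssim(1+r)\frac kn\,k^{-2/5}.
\]

\textbf{Step 3: proof of (ii).} Fix $t\in[k,n]$ and an integer $l\ge1$. Consider the times $i\in[k,t]$ at which $A_i$ holds and $R_i\le l$. By \eqref{green1}, applied from the largest such time, their expected number is $\lesssim l^2p_t$. Multiplying by $e^{1-l}$ and summing over $l$, we get
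\begin{equation}\label{green2}
\sum_{i=k}^t\bE_{n,x}[e^{-R_i};A_i]\lesssim p_t .
\end{equation}
Partition the integers of $[k,n]$ into early blocks $\{i\le n/2:J\le\langle i\rangle<2J\}$ and late blocks $\{i>n/2:J\le\langle i\rangle<2J\}$, where $J=1,2,4,\dots$. For a non-empty block $I$ with scale $J$ and largest element $t$, put $q_I:=\frac ntp_t$. We have $|I|\le J$ and $\min I\ge t/2$, so \eqref{green2} gives $\sum_{i\in I}w_i\lesssim q_I$.

By (i), $q_I\lesssim(1+r)J^{-2/5}$. Also $q_I\le2$ for late blocks, and $J>k/2$ for early ones. Therefore
\begin{align}\label{blocks1}
\sum_IJ^{1/4}q_I^{3/4}&\lesssim\sum_JJ^{1/4}\min\{1,(1+r)J^{-2/5}\}^{3/4}+(1+r)^{3/4}\sum_{J>k/2}J^{-1/20}\nonumber\\
&\lesssim(1+r)^{5/8}+(1+r)^{3/4}k^{-1/20}=(1+r)^{3/4}\eta(r,k).
\end{align}
Raising this to the power $4/3$ and using $\eta\le2$, we also obtain
\begin{equation}\label{blocks2}
\sum_IJ^{1/3}q_I\lesssim(1+r)\eta(r,k).
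\end{equation}
By H\"older's inequality, $\sum_{i\in I}w_i^{3/4}\lesssim J^{1/4}q_I^{3/4}$. So (ii) follows from \eqref{blocks1} and \eqref{blocks2}.

\textbf{Step 4: proof of (iii).} Let $K=0$. By \eqref{onestep}, $\delta_i:=R_i/i-\bE^iR_{i-1}/(i-1)$ is non-negative. Telescoping gives
\begin{equation}\label{telescope}
r-\frac nk\bE_{n,x}[R_k;A_k]=n\sum_{i=k+1}^n\bE_{n,x}[\delta_i;A_i]-\sum_{i=k+1}^n\frac n{i-1}\bE_{n,x}[R_{i-1}^-;A_i].
\end{equation}
By \eqref{onestep}, the last sum is at most $2\mu\sum_{i>k} w_i$, which is controlled by (ii).

For the first sum, split $[k+1,n]$ into blocks as above. Let $I=(t-j,t]$ be one of them, so that $j\le J$ and $t-j\ge t/4$. On $A_t$ we have $\Lambda_t\ge0$. Lemma \ref{entropy}(iii), applied under $\bP_{t,z_t}$, shows that on $A_t$,
\[
\sum_{i\in I}\bE^t\delta_i=\frac{R_t}t-\frac{\bE^tR_{t-j}}{t-j}\le\frac{\log\mu+2\log(j+1)}{t-j}+\frac{j\log t}{t(t-j)}\lesssim\frac{\log(j+1)}t .
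\]
Since $\delta_i\ge0$ and $A_i\subset A_t$ for $i\in I$, the block contributes $\lesssim q_I\log(J+1)$ to \eqref{telescope}. By \eqref{blocks2}, the left side of \eqref{telescope} is therefore $\lesssim(1+r)\eta(r,k)$ in absolute value.

It remains to replace $R_k=\Lambda_k-\log k$ by $\ell_k(S_k)^+$. On $A_k$ we have $0\le\Lambda_k-\ell_k(S_k)^+\le\Lambda_k-\ell_k(S_k)$. The last variable has conditional mean at most $1$ given $\cG_k$, because $\bP_{k,z}(F_k(S_k)\le uF_k(z))\le u$ for $u\in[0,1]$. The replacement thus costs at most $\frac nkp_k(1+\log k)$, which is $\lesssim(1+r)k^{-1/20}$ by (i).
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{S3}

Fix $n$, $x$ and $K$, and abbreviate $N:=N_n(x)$. A particle $u$ of generation $n$ is called \emph{$k$-good} if $V(u)\le x$ and its displacements satisfy $A_k$, that is,
\[
N_i\big(x-V(u)+V(u_i)\big)\ge e^{-K}\qquad\text{for all }k\le i\le n .
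\]
Let $Z_{n,k}(x)$ be the number of $k$-good particles. By the many-to-one formula, $\E Z_{n,k}(x)=nNp_k$. With $\sup\emptyset:=0$, put
\[
U_i(K):=\sup\{Z_i(z)/N_i(z):\ 0<N_i(z)\le e^{-K}\}.
\]

\begin{lemma}\label{bad}
If $r:=\log N+K\ge0$ and $k_*(1+K)^4\le k\le n$, then
\[
\E\big[(Z_n(x)-Z_{n,k}(x))^{3/4}\big]\lesssim\big(N(1+r)\big)^{3/4}\,\eta(r,k)\,\max_{i<n}\E\big[U_i(K)^{3/4}\big].
\]
\end{lemma}

\begin{proof}
Since $r\ge0$, we have $Z_{n,n}(x)=Z_n(x)$. For $k\le i<n$, let $B_i:=Z_{n,i+1}(x)-Z_{n,i}(x)$. The event $A_{i+1}\setminus A_i$ involves only the last $n-i$ steps. Apply the many-to-one formula to each particle of generation $i$. With the function $Z_i$ held fixed under $\bE$, this gives
\[
\E[B_i\mid\cF_i]=\mu^{n-i}\,\bE[Z_i(z_i);A_{i+1}\setminus A_i]=N\,\frac ni\,\bE_{n,x}\Big[\frac{Z_i(z_i)}{N_i(z_i)};A_{i+1}\setminus A_i\Big].
\]
Here we used that a.s.\ $Z_i$ vanishes wherever $F_i$ does. On $A_{i+1}\setminus A_i$, the ratio is at most $U_i(K)$. By \eqref{onestep}, $\frac ni\bP_{n,x}(A_{i+1}\setminus A_i)\le2\mu w_{i+1}$. Conditional Jensen's inequality now yields
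\[
\E B_i^{3/4}\le(2\mu Nw_{i+1})^{3/4}\,\E\big[U_i(K)^{3/4}\big].
\]
We sum over $i$, using the subadditivity of $t\mapsto t^{3/4}$ and Lemma \ref{ballot}(ii).
\end{proof}

\begin{lemma}\label{small}
If $N_n(x)\le1$, then $\E[Z_n(x)^{3/4}]\lesssim N_n(x)^{7/8}$. Moreover, $\sup_i\E[U_i(0)^{3/4}]<\infty$.
\end{lemma}

\begin{proof}
Fix $n_0$ and let
\[
Q:=\sup\big\{N_n(x)^{-7/8}\,\E[Z_n(x)^{3/4}]:\ n\le n_0,\ 0<N_n(x)\le1\big\}.
\]
A non-negative integer is at least its $3/4$-th power, so $Q\le n_0$. For $i\le n_0$, split the range of $z$ in $U_i(K)$ into the intervals $\{e^{-l-1}<N_i(z)\le e^{-l}\}$, $l\ge K$. As $Z_i$ is monotone, monotone convergence on each interval gives
\begin{equation}\label{U}
\E[U_i(K)^{3/4}]\le\sum_{l\ge K}e^{3(l+1)/4}\,Qe^{-7l/8}\lesssim Qe^{-K/8}.
\end{equation}

Now let $n\le n_0$ and $e^{-l-1}<N\le e^{-l}$, where $l\ge0$ is an integer. Take $K:=2l+K_0$ for an integer $K_0\ge1$, and $k:=k_*(1+K)^4$. Then $0\le r\le K$. If $n<k$, then $\E[Z_n(x)^{3/4}]\le nN\lesssim K^4N$. If $n\ge k$, then $\E[Z_{n,k}(x)^{3/4}]\le nNp_k\lesssim K^5N$ by Lemma \ref{ballot}(i), and Lemma \ref{bad} and \eqref{U} control the other particles. In both cases,
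\[
\frac{\E[Z_n(x)^{3/4}]}{N^{7/8}}\lesssim K^5N^{1/8}+K^{3/4}N^{-1/8}Qe^{-K/8}\lesssim K^5e^{-l/8}\big(1+Qe^{-K_0/8}\big).
\]
Hence $Q\le CK_0^5(1+Qe^{-K_0/8})$, with $C$ independent of $K_0$ and $n_0$. Choose $K_0$ such that $CK_0^5e^{-K_0/8}\le\frac12$. Then $Q\le2CK_0^5$ for every $n_0$. This proves the first claim, and \eqref{U} gives the second.
\end{proof}

\emph{From now on, $K=0$.} Define
\[
T_n(x):=N_n(x)\big(1+(\log N_n(x))^+\big),\qquad\xi_n(x):=\frac{Z_n(x)}{T_n(x)},\qquad g_{n,k}(y;x):=\frac{\mu^{n-k}\,\bP(A_k,\ z_k\ge y)}{T_n(x)},
\]
with $0/0:=0$. The function $g_{n,k}(\cdot\,;x)$ is non-increasing, and it vanishes if $N_n(x)<1$. By the many-to-one formula,
\[
\xi_{n,k}(x):=\frac{\E[Z_{n,k}(x)\mid\cF_k]}{T_n(x)}=\sum_{|v|=k}g_{n,k}(V(v);x).
\]

\begin{lemma}\label{conc}
Let $L:=\log N_n(x)\ge0$ and $k_*\le k\le n$. Then
\begin{align}
&\E\Big[\Big(\frac{Z_n(x)-Z_{n,k}(x)}{T_n(x)}\Big)^{3/4}\Big]\lesssim\eta(L,k),\qquad\E[\xi_n(x)^{3/4}]\lesssim1,\label{c1}\\
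&\sup_yg_{n,k}(y;x)\lesssim1,\qquad\operatorname{Var}\Big(\frac{Z_{n,k}(x)}{T_n(x)}\,\Big|\,\cF_k\Big)\lesssim\eta(L,k)\,\xi_{n,k}(x).\label{c2}
\end{align}
Consequently, if $N_n(x_n)\to\infty$, then
\begin{equation}\label{c3}
\lim_{k\to\infty}\limsup_{n\to\infty}d\big(\xi_n(x_n),\xi_{n,k}(x_n)\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{c1} follows from Lemmas \ref{bad} and \ref{small}. The second follows from the first with $k=k_*$, since $\E Z_{n,k_*}(x)=nNp_{k_*}\lesssim T_n(x)$.

For $k\le i\le n$, changing measure on $\cG_i$ gives
\begin{equation}\label{suffix}
\mu^{n-i}\,\bP(A_i)=N\,\frac ni\,\bE_{n,x}\Big[\frac1{N_i(z_i)};A_i\Big]=Nw_i .
\end{equation}
With Lemma \ref{ballot}(ii), this proves the bound on $g_{n,k}$.

Given $\cF_k$, the subtrees rooted in generation $k$ are independent. So $\operatorname{Var}(Z_{n,k}(x)\mid\cF_k)$ is at most the conditional mean number of ordered pairs $(u,u')$ of $k$-good particles with $u_k=u'_k$. For $k<i\le n$, consider the pairs with $u_{i-1}=u'_{i-1}$ and $u_i\ne u_i'$. Of the conditions on $u'$, we keep only that its last $n-i$ displacements satisfy $A_i$. By \eqref{suffix}, each sibling of $u_i$ has on average $Nw_i$ such descendants, \emph{whatever its position}. These pairs therefore contribute at most
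\[
Nw_i\,\E\Big[\sum_{u\ k\text{-good}}\nu(u_{i-1})\,\Big|\,\cF_k\Big]\le C_0Nw_i\,\E[Z_{n,k}(x)\mid\cF_k].
\]
Here $\nu(v)$ is the number of children of $v$, and we applied \eqref{A2} to the $i$-th step. The pairs with $u=u'$ contribute $\E[Z_{n,k}(x)\mid\cF_k]$, and $Nw_n=1$. Summing over $i$ and using Lemma \ref{ballot}(ii) proves \eqref{c2}.

By \eqref{c2} and Chebyshev's inequality, if $t$ exceeds a suitable constant, then on $\{\xi_{n,k}(x)\ge t\}$ the event $\{\xi_n(x)\ge t/2\}$ has conditional probability at least $\frac12$. So \eqref{c1} gives $\P(\xi_{n,k}(x)\ge t)\lesssim t^{-3/4}$. A second application of Chebyshev's inequality gives
\[
\P\big(|Z_{n,k}(x)/T_n(x)-\xi_{n,k}(x)|>\varepsilon\big)\lesssim t^{-3/4}+t\varepsilon^{-2}\eta(L,k).
\]
Together with \eqref{c1}, this proves \eqref{c3}.
\end{proof}

The limit is identified by the next proposition, which is proved in Section \ref{S5}. Admissible $\theta$-sequences exist for every $\theta\in[0,\theta_c]$. One can take $x_n=n^2$ for $\theta=0$, take $x_n=-n\phi'(\theta)$ for $0<\theta<\theta_c$, and use a diagonal choice for $\theta=\theta_c>0$.

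\begin{prop}\label{key}
For each $\theta\in[0,\theta_c]$ there is a finite random variable $\cW(\theta)$, a.s.\ positive on survival, such that $\xi_n(x_n)\to\cW(\theta)$ in probability along every admissible $\theta$-sequence. If $s(\theta)>0$, then $\cW(\theta)=W_\infty(\theta)/s(\theta)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\theta_j\to\theta$ in $[0,\theta_c]$. By Proposition \ref{key}, we can choose $n_1<n_2<\cdots$ and levels $x_{n_j}$ such that
\[
N_{n_j}(x_{n_j})\ge j,\qquad|\vartheta(x_{n_j}/n_j)-\theta_j|\le1/j,\qquad d\big(\xi_{n_j}(x_{n_j}),\cW(\theta_j)\big)\le1/j .
\]
These levels form an admissible $\theta$-sequence. Applying the proposition to it gives $\cW(\theta_j)\to\cW(\theta)$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (ii) follows from Lemma \ref{small}. Suppose that (i) fails for some $\varepsilon$. Then the probability in (i) stays bounded away from $0$ along pairs $(n,x_n)$ with $N_n(x_n)\to\infty$. Necessarily $n\to\infty$, and by compactness we may assume that $\vartheta(x_n/n)\to\theta$. By Proposition \ref{key} and Theorem \ref{thm2}, both $\xi_n(x_n)$ and $\cW(\vartheta(x_n/n))$ tend to $\cW(\theta)$ in probability. As $T_n(x_n)\sim N_n(x_n)\log N_n(x_n)$, this is a contradiction.
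\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{ratio}(i), $(x_n)$ is an admissible $\theta_\rho$-sequence. Also $s(\theta_\rho)\ge\rho>0$ and $T_n(x_n)/\E Z_n(x_n)\to\rho$. So the first claim follows from Proposition \ref{key}. In the special case, $\theta_c=1$, $s(1)=m$, and $\Gamma(a)=a$ for $a\le m$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{S4}

\paragraph{Proof of (i).} Put $t_n:=\kappa_n/\log\kappa_n$. Then $t_n\to\infty$ and $t_n=o(\mu^n/n)$. Fix $c>0$. As $N_n$ is continuous, $N_n(\alpha_n(ct_n))=ct_n$ for large $n$. By Lemma \ref{ratio}(i), $(\alpha_n(ct_n))$ is an admissible $\theta_\rho$-sequence. Hence
\[
Z_n(\alpha_n(ct_n))/\kappa_n\longrightarrow c\,\cW(\theta_\rho)\quad\text{in probability.}
\]
Now $M_n^{(\kappa_n)}\le x$ if and only if $Z_n(x)\ge\kappa_n$. So, outside events of vanishing probability, $N_n(M_n^{(\kappa_n)})\le ct_n$ on $\{c\cW(\theta_\rho)>1\}$, and $N_n(M_n^{(\kappa_n)})\ge ct_n$ on $\{c\cW(\theta_\rho)<1\}$. As $c$ is arbitrary, the first limit follows.

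The support of $Y$ is uncountable, so $\G=\mathbb Z\times\R$. Lemma \ref{ratio}(ii) and Proposition \ref{key} give $Z_n(\alpha_n(t_n)+y)/\kappa_n\to e^{\theta_\rho y}\cW(\theta_\rho)$ for every $y\in\R$. The second limit follows in the same way. \hfill$\Box$

\paragraph{Proof of (ii).} For $0<\theta<\theta_c$, \eqref{cramer} shows that $\alpha_n\le-n\phi'(\theta)$ for large $n$. Hence $(\alpha_n)$ is a $\theta_c$-sequence. Let $y>0$ be the difference of two points in the support of $Y$, so that $(0,y)\in\G$. We have $N_n(\alpha_n-y)<1\le N_n(\alpha_n)$. By Lemma \ref{ratio}(ii), for each $j\in\mathbb Z$ all limit points of $N_n(\alpha_n+jy)$ lie in $[e^{\theta_cjy},e^{\theta_c(j+1)y}]$. Theorem \ref{thm1}(ii) gives $\limsup_n\P^*(M_n\le\alpha_n+jy)\to0$ as $j\to-\infty$. Theorems \ref{thm1}(i) and \ref{thm2}, with the positivity of $\cW(\theta_c)$, give $\limsup_n\P^*(M_n>\alpha_n+jy)\to0$ as $j\to+\infty$. \hfill$\Box$

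\section{Proof of Proposition \ref{key}}\label{S5}

Fix $\theta\in[0,\theta_c]$. Let $(x_n)$ be an admissible $\theta$-sequence and let $(j,y)\in\G$. By Lemma \ref{ratio}(ii), the levels $x_n-y$ at times $n-j$ again form an admissible $\theta$-sequence, and
\begin{equation}\label{Tratio}
T_{n-j}(x_n-y)/T_n(x_n)\longrightarrow e^{-\theta y-j\phi(\theta)} .
\end{equation}
We first show that such a shift does not affect the normalized count.

\begin{lemma}\label{shift}
For every admissible $\theta$-sequence and every $(j,y)\in\G$, we have $d(\xi_{n-j}(x_n-y),\xi_n(x_n))\to0$.
\end{lemma}

\begin{proof}
Fix $k\ge k_*$ and $y_0\in\R$, and write $g_n(x):=g_{n,k}(y_0;x)$. These functions are uniformly bounded by \eqref{c2}. Fix also $j\ge2$, and put $\pi_n:=\mu^jT_{n-j}(x_n-S_j)/T_n(x_n)$. Conditioning on the last $j$ steps in the definition of $g_n$ gives
\[
g_n(x_n)=\bE\big[\pi_n\,g_{n-j}(x_n-S_j);\ N_{n-i}(x_n-S_i)\ge1\text{ for }0\le i<j\big].
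\]
By Lemma \ref{ratio}(ii), $\bP$-a.s.\ the event in this formula holds for large $n$, and $\pi_n$ tends to $\mu^je^{-\theta S_j-j\phi(\theta)}$. This limit is the density of $\bP_\theta$ on the first $j$ steps.

Let $L_n:=\log N_n(x_n)$. By \eqref{onestep}, $\bE_{n,x_n}R_{n-j}^+\le L_n+\mu^j$ for large $n$. Hence
\[
\bE\pi_n=\frac n{n-j}\cdot\frac{1+\bE_{n,x_n}R_{n-j}^+}{1+L_n}\le1+o(1).
\]
By Fatou's and Scheff\'e's lemmas, $\pi_n$ converges in $L^1(\bP)$. Thus, with $G_n:=g_{n-j}(x_n-S_j)$,
\[
g_n(x_n)=\bE_\theta G_n+o(1),\qquad g_{n-1}(x_n-y)=\bE_\theta[G_n\mid Y_1=y]+o(1)\quad(y\in\Sigma).
\]
The second identity is the first one for the shifted sequence, with $j-1$ in place of $j$.

The variables $\bE_\theta[G_n\mid Y_i]-\bE_\theta G_n$, $i\le j$, are projections of $G_n$ on orthogonal subspaces. By symmetry they have the same variance, which is therefore $\lesssim1/j$. It follows that
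\[
\limsup_n\bE_\theta\big[(g_{n-1}(x_n-Y)-g_n(x_n))^2\big]\lesssim1/j .
\]
The left side does not depend on $j$, so it is zero. The laws of $Y$ under $\bP$ and $\bP_\theta$ are equivalent, so $\bE|g_{n-1}(x_n-Y)-g_n(x_n)|\to0$.

Integrating in $y_0$ against the law of $S_k$, we get $\bE\,d(\xi_{n-1,k}(x_n-Y),\xi_{n,k}(x_n))\to0$. Now let $k\to\infty$, and use \eqref{c3} for $(x_n)$ and for each shifted sequence. By bounded convergence,
\begin{equation}\label{aeshift}
\bE\,d\big(\xi_{n-1}(x_n-Y),\xi_n(x_n)\big)\longrightarrow0 .
\end{equation}

We finish with a sandwich argument. The function $Z_{n-j}$ is monotone, $(\xi_n(x_n))$ is tight, and the limit in \eqref{Tratio} is continuous in $y$. So the conclusion of the lemma holds at $(j,y)\in\G$ as soon as it holds at points $(j,y'),(j,y'')\in\G$ with $y'\le y\le y''$ and $y''-y'$ arbitrarily small. By \eqref{aeshift}, every subsequence has a further subsequence along which the conclusion holds at $(1,y)$ for almost every $y$ under the law of $Y$. It therefore holds at $(1,y)$ for every $y\in\Sigma$, along the whole sequence. The pairs in $\G$ at which it holds for all admissible $\theta$-sequences form a group. This group contains $\G_0$, and so it equals $\G$ by \eqref{sandwich}.
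\end{proof}

If $\xi$ is a function of the branching random walk, let $\xi^v$ be the same function of the subtree rooted at $v$, with positions measured from $V(v)$. We use two published results on the equation
\begin{equation}\label{fp}
\xi=\sum_{|v|=1}e^{-V_\theta(v)}\xi^v\quad\text{a.s.}
\end{equation}

\smallskip\noindent
(a) \emph{Uniqueness} \cite[Proposition 2.1, Theorem 6.2(a) and Proposition 6.4]{ABM}. Suppose that the number of weights has a finite mean larger than $1$. Suppose also that the expected sum of their $\beta$-th powers equals $1$ for $\beta=1$ and exceeds $1$ for $0\le\beta<1$. Then \eqref{fp} has a finite, non-negative, non-zero solution $\Omega$ which is a function of the weights, and every such solution is a.s.\ a constant multiple of $\Omega$.

Here the expected sum is $e^{\phi(\beta\theta)-\beta\phi(\theta)}$. The hypotheses hold because $\phi(0)>0$ and $\phi(t)/t$ is strictly decreasing on $(0,\theta_c]$. A non-negative solution $\xi$ which is a function of the branching random walk is automatically a function of the weights, since $e^{-\xi}=\lim_j\E[e^{-\xi}\mid\cF_j]$ and these conditional expectations depend only on the weights. Finally, $\P(\Omega=0)<1$ is a fixed point of the generating function of $\nu$, so $\Omega>0$ a.s.\ on survival.

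\smallskip\noindent
(b) \emph{Biggins' theorem} (see \cite{Lyons}). If $s(\theta)>0$ and $\E[W_1(\theta)(\log W_1(\theta))^+]<\infty$, then $\E W_\infty(\theta)=1$.

The moment condition follows here from $s(\theta)>0$. Indeed, by convexity,
\[
W_1(\theta)(\log W_1(\theta))^+\le\sum_{|v|=1}e^{-V_\theta(v)}\big(\log\nu+V_\theta(v)^-\big),
\]
and by \eqref{A2} the right side has mean at most $C_0+\bE_\theta[(\theta Y+\phi(\theta))^-]<\infty$. When $s(\theta)>0$, we accordingly take $\Omega=W_\infty(\theta)$.

\begin{proof}[Proof of Proposition \ref{key}]
\textbf{Step 1: subsequential limits.} Let $(x_n)$ be an admissible $\theta$-sequence. The functions $g_{n,k}(\cdot\,;x_n)$ are monotone and uniformly bounded. By Helly's theorem, along a subsequence they converge pointwise for every $k\ge k_*$. Then each $\xi_{n,k}(x_n)$ converges a.s. By \eqref{c3}, $\xi_n(x_n)$ is Cauchy for $d$, so it converges in probability to a finite function $\xi$ of the branching random walk. We work along this subsequence and write $T_n:=T_n(x_n)$.

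By Lemma \ref{shift} and \eqref{Tratio},
\begin{equation}\label{sub}
Z_{n-j}(x_n-y)/T_n\longrightarrow e^{-\theta y-j\phi(\theta)}\xi\quad\text{in probability, for all }(j,y)\in\G .
\end{equation}
Apply this, conditionally on $\cF_1$, to each term of $Z_n(x_n)=\sum_{|v|=1}Z_{n-1}^v(x_n-V(v))$. We see that $\xi$ solves \eqref{fp}. By (a), $\xi=c\,\Omega$ for a constant $c\ge0$. It remains to show that $c$ is positive and does not depend on the sequence, and that $c=1/s(\theta)$ when $s(\theta)>0$.

\textbf{Step 2: the constant is unique.} For $k\ge k_*$ and $|v|\ge k$, put $\chi_k(v):=\ell_k(V(v_k))^+/k\in[0,\log\mu]$. Define
\[
H_{n,k}:=\sum_{u\ k\text{-good}}\chi_k(u),\qquad\text{so that}\qquad\E H_{n,k}=N_n(x_n)\,\frac nk\,\bE_{n,x_n}\big[\ell_k(S_k)^+;A_k\big].
\]
Lemma \ref{ballot}(iii) gives
\begin{equation}\label{norm}
\limsup_n\big|\E H_{n,k}/T_n-1\big|\lesssim k^{-1/20}.
\end{equation}

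We compute the limit of $H_{n,k}/T_n$. For $|v|=j\ge k$, let $\sigma_k(v):=\max_{k\le i\le j}(\alpha_i-V(v_i))^+$. A particle $u$ of generation $n$ lies below $x_n$ and respects the barrier at times $k,\dots,j$ exactly when $V(u)\le x_n-\sigma_k(u_j)$. The sum of $\chi_k(u)$ over these particles is
\[
H_{n,k,j}:=\sum_{|v|=j}\chi_k(v)\,Z^v_{n-j}\big(x_n-V(v)-\sigma_k(v)\big).
\]
Such a particle is $k$-good if it is $j$-good. Hence
\begin{equation}\label{HH}
0\le H_{n,k,j}-H_{n,k}\le\big(Z_n(x_n)-Z_{n,j}(x_n)\big)\log\mu .
\end{equation}
The quantile $\alpha_i$ lies in the support of $S_i$, so $(i,\alpha_i)\in\G$. Therefore $(j,V(v)+\sigma_k(v))\in\G$ a.s. Applying \eqref{sub} conditionally on $\cF_j$, we obtain
\[
\frac{H_{n,k,j}}{T_n}\longrightarrow c\,\Xi_{k,j}\quad\text{in probability},\qquad\Xi_{k,j}:=\sum_{|v|=j}\chi_k(v)\,e^{-V_\theta(v)-\theta\sigma_k(v)}\,\Omega^v .
\]
The function $\sigma_k$ is non-decreasing along lines of descent, and $\Omega$ solves \eqref{fp}. So $\Xi_{k,j}$ decreases, as $j\to\infty$, to a limit $\Xi_k\le\Omega\log\mu$. By \eqref{HH} and \eqref{c1}, $H_{n,k}/T_n\to c\,\Xi_k$ in probability.

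For fixed $k$, the variables $H_{n,k}/T_n$ are bounded in $L^2$. This follows from \eqref{c2}, because \eqref{A2} implies $\E\nu^2<\infty$, so that the size of generation $k$ is square integrable. Hence the means converge. By \eqref{norm} with $k$ large, $c>0$, and moreover
\begin{equation}\label{const}
\lim_{k\to\infty}\E\,\Xi_k=1/c .
\end{equation}
The variables $\Xi_k$ do not depend on the sequence $(x_n)$, so neither does $c$. Every subsequence of an admissible $\theta$-sequence thus has a further subsequence along which $\xi_n(x_n)\to c\,\Omega$. This proves the convergence, with $\cW(\theta):=c\,\Omega$.

\textbf{Step 3: the constant when $s(\theta)>0$.} Now $\Omega=W_\infty(\theta)$ has mean $1$. Let
\[
\Xi_k^*:=\sum_{|v|=k}\chi_k(v)e^{-V_\theta(v)}\Omega^v,\qquad\text{so that}\qquad\Xi_k\le\Xi_k^*\le\Omega\log\mu .
\]
By \eqref{sub}, $c\,\Xi_k^*$ is the limit in probability of $T_n^{-1}\sum_{|u|=n}\chi_k(u)1_{\{V(u)\le x_n\}}$. This sum exceeds $H_{n,k}$ by at most $(Z_n(x_n)-Z_{n,k}(x_n))\log\mu$. By \eqref{c1} and Fatou's lemma, $\Xi_k^*-\Xi_k\to0$ in probability as $k\to\infty$. By dominated convergence, the same holds in $L^1$. Thus \eqref{const} and the many-to-one formula give
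\[
\frac1c=\lim_{k\to\infty}\E\,\Xi_k^*=\lim_{k\to\infty}\bE_\theta\big[\ell_k(S_k)^+/k\big].
\]

The integrand is bounded, so it suffices to check that $\ell_k(S_k)/k\to s(\theta)$ in $\bP_\theta$-probability. For $\theta=0$, this follows from $\bP(F_k(S_k)\le e^{-\varepsilon k})\le e^{-\varepsilon k}$. For $\theta>0$, the law of large numbers gives $S_k/k\to a:=\bE_\theta Y\in(y_*,\infty)$. Since $a=-\phi'(\theta-)$, we have $\Gamma(a)=\phi(\theta)+a\theta=s(\theta)$. The claim then follows from \eqref{cramer} and the continuity of $\Gamma$ at $a$. Hence $c=1/s(\theta)$.
\end{proof}

\end{document}
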